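# FIRST-ORDER PHASE TRANSITIONS IN THE POTTS AND RANDOM-CLUSTER MODELS ON TRANSITIVE GRAPHS

Claude

*Autonomous unpublished manuscript*

In this paper we prove that for large $q$ the spontaneous magnetization of the $q$-state Potts model is discontinuous on every transitive graph on which the model has a phase transition, that is, on every transitive graph of superlinear growth. If the graph is unimodular, in particular if it is a Cayley graph, the jump occurs at the critical point and goes from 0 to nearly 1. The results hold for the random-cluster model with real $q$, and they locate the transition to leading order. The proofs rewrite the model as an Ising model with a temperature-dependent prior, and they use neither reflection positivity nor cluster expansions. Finally, on unimodular graphs of small spectral radius we prove discontinuity for all $q\ge3$, and we find the limits of the critical point and of the jump as the spectral radius tends to 0.

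**1. Introduction.** The Potts model is the standard example of a spin system with a first-order transition in the temperature. On $\mathbb Z^d$, $d\ge2$, Kotecký and Shlosman [20] proved by reflection positivity that the transition is discontinuous when the number $q$ of states is large. Pirogov–Sinai theory extends this result to the random-cluster model with large real $q$ [21]. Discontinuity is also known for $q>4$ on $\mathbb Z^2$ [6], for integer $q\ge3$ in high dimensions [3] or with interactions of long finite range [10], and for $q>2$ on regular trees [12].

Following the program of Benjamini and Schramm [2], one asks which of these phenomena occur on all transitive graphs. A phase transition exists if and only if the graph has superlinear growth [7]. For $q=2$ it is continuous on every nonamenable unimodular graph [17]. For large $q$, the free and wired critical points of a nonamenable graph differ [14, 18], and there is a first-order transition on random regular graphs [15]. These results do not decide whether the magnetization on a general transitive graph jumps when $q$ is large. As far as we know, that question has been open in both the amenable and the nonamenable case.

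The lattice proofs do not transfer. A general graph has no reflections. Its contours need not be connected at any bounded range [25]. If it is nonamenable, then boundary terms are as large as volume terms.

The random-cluster model gives a set $\omega$ of open edges the weight
$$(e^\beta-1)^{|\omega|}q^{k(\omega)},$$
where $\beta>0$ is the inverse temperature and $k(\omega)$ is the number of clusters. Let $\theta(\beta)$ be the probability, under wired boundary conditions, that a given vertex lies in an infinite cluster, and let $\beta_c=\inf\{\beta:\theta(\beta)>0\}$. For integer $q$, $\theta$ is the spontaneous magnetization of the Potts model.

Our main result, Theorem 3.1, answers the question above. On every transitive graph of superlinear growth, $\theta$ has a jump whose size tends to 1 as $q\to\infty$. On every unimodular one,
$$\theta(\beta_c)\to1\qquad\text{and}\qquad \beta_c\sim\frac{2\log q}{D+\iota},$$
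where $D$ is the degree and $\iota$ is the edge-isoperimetric constant. This covers every Cayley graph of every finitely generated group that is not virtually cyclic.

Our proofs have two ideas in common with the analysis of the mean-field Blume–Emery–Griffiths model by Ellis, Otto and Touchette [9], and we borrow a third from it. They move everything except a symmetric pair interaction into a prior measure depending on $\beta$. They fix $\beta$ and vary a more convenient parameter. They deduce the order of the transition from the convex–concave shape of the derivative of a cumulant generating function.

Here the prior absorbs the one-body part of the energy together with $q-1$ of the colors. It is not a product measure, but it is log-supermodular. On amenable graphs this property yields, for regions of arbitrary shape, bounds on partition functions of the kind that Pirogov–Sinai theory obtains by induction [26]. A Peierls argument then works although no symmetry relates the two phases. On nonamenable graphs we fix $\beta$ and vary an external field. This shows that infinite clusters of intermediate density have a large boundary, which is too costly when $q$ is large.

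The third idea gives a result for small $q$, Theorem 4.1. One consequence is that every finitely generated nonamenable group has a Cayley graph on which the Potts transition is discontinuous for all $q\ge3$.

Section 2 contains the definitions and the facts that we quote. Section 3 treats large $q$, and Section 4 treats graphs of small spectral radius. Section 5 compares the amenable and nonamenable cases and says what remains open.

**2. Transitive graphs and random-cluster measures.** Throughout, $G=(V,E)$ is an infinite, connected, simple, vertex-transitive graph of finite degree $D$, and $o$ is a fixed vertex. It has superlinear growth if the balls $B(o,n)$ satisfy $\limsup|B(o,n)|/n=\infty$.

For finite $A\subset V$, let $\partial A$ be the set of edges with exactly one end in $A$, and let $e(A)$ be the number of edges with both ends in $A$. The number of edges touching $A$ is
$$\bar e(A)=e(A)+|\partial A|=\tfrac12(D|A|+|\partial A|).\tag{2.1}$$
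Put $\iota=\inf|\partial A|/|A|$. The graph is amenable if $\iota=0$. A Følner sequence is a sequence of finite sets with $|\partial\Lambda_n|/|\Lambda_n|\to0$.

Let $P$ be the transition operator of simple random walk. Its norm $\rho$ on $\ell^2(V)$ is the spectral radius, and $\rho<1$ if and only if $\iota>0$. The graph is unimodular if $\sum_yF(o,y)=\sum_yF(y,o)$ for every automorphism-invariant $F\ge0$. Cayley graphs and amenable transitive graphs are unimodular. These facts can be found in [22].

A *hole* of a finite set is a finite component of its complement. A *droplet* is a finite, nonempty, connected set without holes. Let $K$ be finite and connected, and let $\hat K$ be the union of $K$ and its holes. Then $\hat K$ and each hole are droplets, and $\partial K$ is the disjoint union of their boundaries.

THEOREM 2.1 ([7, 8]). *If $G$ has superlinear growth, then there exists $\kappa\in[1,\infty)$ such that, for every $m$, at most $\kappa^m$ minimal edge cutsets of size $m$ separate $o$ from infinity.*

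Indeed, [7] proves that Bernoulli percolation on $G$ has $p_c<1$, and [8] proves that $p_c<1$ implies the bound. A droplet containing $o$ is determined by its boundary, which is such a cutset. Hence at most $\kappa^m$ droplets $L\ni o$ have $|\partial L|=m$. We also need the following form of a theorem of Mader [23].

LEMMA 2.2. *Every finite nonempty $A\subset V$ has $|\partial A|\ge D$.*

PROOF. Among the sets with smallest boundary, choose $A$ of smallest size. Suppose that an image $A'$ of $A$ under an automorphism meets $A$. Since $|\partial(A\cap A')|+|\partial(A\cup A')|\le2|\partial A|$, minimality gives $A'=A$. Thus all vertices of $A$ have the same number $j\ge1$ of neighbors outside $A$. It follows that $|\partial A|=j|A|\ge j(D-j+1)\ge D$. $\square$

For finite $\Lambda$, let $\phi^0_\Lambda$ be the random-cluster measure on the subgraph induced by $\Lambda$, and let $Z_q(\Lambda)$ be its partition function. The wired measure $\phi^1_\Lambda$ lives on the edges touching $\Lambda$, with $V\setminus\Lambda$ contracted to a single boundary vertex. In its partition function $Z^1(\Lambda)$ the cluster of that vertex is not counted. An external field $t\ge0$ is introduced by joining every $x\in\Lambda$ to the boundary vertex by an extra edge of weight $e^t-1$. Except in Section 3.3 we take $t=0$.

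We use the following standard facts for $q\ge1$ [11, 14]. The measures are positively associated and increase with the edge weights. For $t=0$ they are dominated by Bernoulli percolation with parameter $1-e^{-\beta}$. As $\Lambda\uparrow V$, the measures $\phi^0_\Lambda$ increase to a limit $\phi^0$, which is left-continuous in $\beta$.

Under $\phi^1_\Lambda$, let $h_x$ be the indicator that $x$ lies in the boundary cluster. The law of $h=(h_x)$ decreases to an automorphism-invariant limit, for which we write $\mathbf P$ and $\mathbf E$, and $\theta=\mathbf Eh_o$. Probabilities of increasing local events under $\mathbf P$ are infima of continuous nondecreasing functions. They are therefore right-continuous in $\beta$ and in $t$.

A set function $F$ is *supermodular* if $F(A\cup B)+F(A\cap B)\ge F(A)+F(B)$. Equivalently, $F(A\cup\{x\})-F(A)$ is nondecreasing in $A\not\ni x$. We define
$$\lambda=D\beta,\qquad\gamma(w)=\frac{e^w-1}{e^w+q-1}.$$

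LEMMA 2.3. *Let $q\ge1$.*

(a) *For $x\notin A$, let $n_K$ be the number of neighbors of $x$ in a cluster $K$ of a configuration on $A$. Then*
$$\frac{Z_q(A\cup\{x\})}{Z_q(A)}=q\,\phi^0_A\Big[\prod_K\Big(1+\frac{e^{\beta n_K}-1}{q}\Big)\Big],\tag{2.2}$$
*and $\log Z_q$ is supermodular.*

(b) *We have $\theta\le\mathbf E\,\gamma(\lambda\,Ph(o))$. In particular, $\theta>0$ implies $\beta\ge(\log q)/D$.*

PROOF. (a) Given the configuration on $A$, the new vertex contributes a factor $q$. The edges from $x$ to $K$ are either all closed, or they contribute the total weight $e^{\beta n_K}-1$ and remove one cluster. This gives (2.2). Since $q\ge1$, the product does not decrease when two clusters merge or when vertices are added. As $\phi^0_A$ increases with $A$, so does (2.2).

(b) Under $\phi^1_\Lambda$, condition on the edges not touching $o$, and suppose that they join $n$ neighbors of $o$ to the boundary. The computation in part (a) shows that $o$ is joined to the boundary with odds $(e^{\beta n}-1)/q$, hence with probability $\gamma(\beta n)$. Since $\beta n\le\lambda Ph(o)$, the first claim follows in the limit. For $c\in[0,1]$, convexity of the exponential gives $\gamma(\lambda c)\le c(e^\lambda-1)/q$. Therefore $\theta\le\theta e^\lambda/q$. $\square$

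**3. Structure of the phase transition for large $q$.** We begin with the main theorem. Its hypothesis cannot be weakened, since on a graph of linear growth $\theta$ vanishes identically.

THEOREM 3.1. *Let $G$ have superlinear growth, and let $0<\varepsilon<1/2$. For every sufficiently large real $q$ there exists $\beta_*\in(0,\infty)$ with the following properties.*

(a) *$\theta(\beta)\le\varepsilon$ for $\beta<\beta_*$, and $\theta(\beta)\ge1-\varepsilon$ for $\beta\ge\beta_*$.*

(b) *If $G$ is unimodular, then $\beta_*=\beta_c$. Thus $\theta$ jumps at $\beta_c$ from $0$ to at least $1-\varepsilon$.*

(c) *As $q\to\infty$, both $\beta_c/\log q$ and $\beta_*/\log q$ converge to $2/(D+\iota)$.*

Theorem 3.1 is derived in Section 3.5 from the next two theorems.

THEOREM 3.2. *Let $G$ be amenable and of superlinear growth, and let $q\ge(4\kappa)^{2D}$.*

(a) *$\beta_c\le(2/D)\log q+2\log(2\kappa)$.*

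(b) *$\theta(\beta_c)\ge1-2\kappa^Dq^{-1/2}$.*

(c) *At $\beta_c$, the free measure $\phi^0$ has no infinite cluster. Hence an ordered and a disordered phase coexist there.*

THEOREM 3.3. *Let $G$ be nonamenable, and let $0<\varepsilon<1/2$. For all sufficiently large $q$, the function $\theta$ takes no value in $(\varepsilon,1-\varepsilon)$. If $G$ is also unimodular, then it takes no value in $(0,1-\varepsilon)$.*

Section 3.1 introduces the representation on which both proofs rest. Theorem 3.2 is proved in Section 3.2, and Theorem 3.3 in Sections 3.3 and 3.4. From now on $q\ge2$.

3.1. *Reduction to an Ising-type model.* We use the coloring of [4]. The boundary cluster is colored red. Every other cluster is independently colored red with probability $1/q$ and white otherwise. Let $s_x$ be the indicator that $x$ is red, and let $N$ be the set of white vertices. Summing over the edges for fixed $N$ gives
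$$Z_q(A)=\sum_{N\subset A}e^{\beta e(A\setminus N)}Z_{q-1}(N),\qquad Z^1(A)=\sum_{N\subset A}e^{\beta[\bar e(A)-\bar e(N)]}Z_{q-1}(N).\tag{3.1}$$
Let $\mu_\Lambda$ be the law of the coloring under $\phi^1_\Lambda$. By (2.1), it gives to $N\subset\Lambda$ a probability proportional to
$$u(N)=e^{-\beta|\partial N|/2}\,\pi_\beta(N),\qquad\text{where }\ \pi_\beta(N)=e^{-\beta D|N|/2}Z_{q-1}(N).\tag{3.2}$$
This is an Ising model with prior $\pi_\beta$. An external field multiplies the prior by $e^{-t|N|}$.

By Lemma 2.3(a), $\log u$ is supermodular. In other words, $\mu_\Lambda$ satisfies the FKG lattice condition; compare [13]. For $\Lambda\subset\Lambda'$, the measure $\mu_\Lambda$ is $\mu_{\Lambda'}$ conditioned to be red outside $\Lambda$. Hence the law of $s$ decreases to an invariant limit $\mu$, which is right-continuous in $t$. Its density is
$$r=\mu(s_o=1)=\theta+(1-\theta)/q.\tag{3.3}$$
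If $U$ and $U'$ are increasing local events and $U'$ depends only on spins outside $\Lambda$, then $\mu(U)\le\mu(U\mid U')\le\mu_\Lambda(U)$. Thus $\mu$ is mixing, and invariant events have probability 0 or 1.

Given the other spins, with white set $N$, a vertex $x\in\Lambda$ is red with odds
$$e^{\lambda m}\frac{Z_{q-1}(N)}{Z_{q-1}(N\cup\{x\})}\ \ge\ \frac{e^{\lambda(2m-1)}}{q-1},\qquad m=Ps(x).\tag{3.4}$$
The inequality holds because each factor of the product in (2.2) is at most $e^{\beta n_K}$.

Finally, we define
$$W(A)=e^{-\beta|\partial A|/2}Z^1(A)=e^{\beta D|A|/2}\sum_{N\subset A}u(N).$$
The four functions theorem [1], applied to $u$ and the families of subsets of $A$ and of $B$, shows that $\log W$ is supermodular.

3.2. *Amenable graphs.* In this subsection $G$ is amenable. The first lemma is a version of Shearer's inequality [5], proved with the random orderings of [19].

LEMMA 3.4. *There exists $f=f(\beta,q)$ such that both $F=\log Z_q$ and $F=\log W$ have the following properties.*

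(a) *$F(A)\le f|A|$ for every finite $A$.*

(b) *$F(\Lambda_n)/|\Lambda_n|\to f$ along every Følner sequence.*

(c) *$\liminf_{\Lambda\uparrow V}[F(\Lambda)-F(\Lambda\setminus A)]\ge f|A|$ for every finite $A$.*

PROOF. Each $F$ is invariant and supermodular, and $F(\varnothing)=0$. Its increments are bounded, by (2.2) and (3.4). Order $V$ by independent uniform labels. For $x\in A$, let $A_{<x}$ be the set of elements of $A$ that precede $x$, and put
$$\delta(x,A)=E[F(A_{<x}\cup\{x\})-F(A_{<x})].$$
Then $F(A)=\sum_{x\in A}\delta(x,A)$. As $A\uparrow V$, the quantity $\delta(x,A)$ increases to a limit $f$, which by transitivity does not depend on $x$. This gives (a). It also gives (b), because for each $R$ all but $o(|\Lambda_n|)$ vertices $x\in\Lambda_n$ satisfy $B(x,R)\subset\Lambda_n$.

Adding the vertices of $A$ to $\Lambda\setminus A$ in the random order and using supermodularity, we get $F(\Lambda)-F(\Lambda\setminus A)\ge\sum_{x\in A}\delta(x,\Lambda)$. This gives (c).

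By (3.1), $Z_q(A)\le Z^1(A)\le e^{\beta|\partial A|}Z_q(A)$. Part (b) therefore shows that the two functions have the same constant $f$. $\square$

For $A\subset\Lambda$, let $\mathcal E_A$ be the event that every edge between $A$ and $\Lambda\setminus A$ has a red end in $A$ and a white end in $\Lambda\setminus A$. Let $C$ be the cluster of $o$. The next proposition gives Peierls bounds at every $\beta$, without any knowledge of which phase is stable.

PROPOSITION 3.5. (a) *Along a Følner sequence, uniformly in $A\subset\Lambda_n$,*
$$\mu_{\Lambda_n}(\mathcal E_A)\le\exp[-\beta|\partial A|/2+o(|\Lambda_n|)].$$

(b) *For finite $L$, the $\mu$-probability that every edge of $\partial L$ has a white end in $L$ and a red end outside $L$ is at most $e^{-\beta|\partial L|/2}$.*

(c) *For every droplet $L\ni o$, we have $\phi^0(|C|<\infty,\ \hat C=L)\le q\,e^{-\beta|\partial L|/2}$.*

PROOF. Let $T=\partial A\setminus\partial\Lambda$, $N_1=N\cap A$ and $N_2=N\setminus A$. On $\mathcal E_A$ no edge joins $N_1$ to $N_2$, so $Z_{q-1}(N)=Z_{q-1}(N_1)Z_{q-1}(N_2)$.

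Consider the edges that touch $\Lambda$ but not $N$. Exactly $\bar e(A)-\bar e(N_1)-|T|$ of them touch $A$. The others lie inside $\Lambda\setminus(A\cup N_2)$ or belong to $\partial\Lambda\setminus\partial A$. Summing over $N_1$ and $N_2$ and using (3.1), we obtain
$$\begin{aligned}\mu_\Lambda(\mathcal E_A)&\le e^{-\beta|T|+\beta|\partial\Lambda\setminus\partial A|}\,\frac{Z^1(A)Z_q(\Lambda\setminus A)}{Z^1(\Lambda)}\\&=e^{-\beta|T|/2+\beta|\partial\Lambda\setminus\partial A|/2}\,\frac{W(A)Z_q(\Lambda\setminus A)}{W(\Lambda)}.\end{aligned}\tag{3.5}$$

(a) By parts (a) and (b) of Lemma 3.4, the last ratio is at most $e^{o(|\Lambda_n|)}$. Also $|T|\ge|\partial A|-|\partial\Lambda_n|$.

(b) Take $A=\Lambda\setminus L$, where $\Lambda$ contains $L$ and its neighbors. Then $T=\partial L$ and $\partial\Lambda\subset\partial A$. By parts (a) and (c) of Lemma 3.4, the upper limit of the last ratio in (3.5) as $\Lambda\uparrow V$ is at most 1.

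(c) If $\hat C=L$, then $\partial L$ is closed and all its ends in $L$ belong to $C$. Color the clusters in $L$. With probability $1/q$ the cluster $C$ is red, and then the white set $N\subset L$ satisfies $e(L\setminus N)=\bar e(L)-\bar e(N)-|\partial L|$. Hence, for large $\Lambda$,
$$\phi^0_\Lambda(\hat C=L)\le q\,e^{-\beta|\partial L|}\frac{Z^1(L)Z_q(\Lambda\setminus L)}{Z_q(\Lambda)}=q\,e^{-\beta|\partial L|/2}\,\frac{W(L)Z_q(\Lambda\setminus L)}{Z_q(\Lambda)}.$$
The event is local, and we conclude as in (b). $\square$

Part (b) controls finite white islands. To control infinite interfaces as well, we erase the small contours. For $S\subset V$ and $M\in\mathbb N$, let $S'$ be the union of the components of $S$ having more than $M$ vertices. Let $A_M(S)$ be the union of $S'$ and the components of $V\setminus S'$ having at most $M$ vertices. The definition has three immediate consequences.

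1. Whether $x\in A_M(S)$ depends only on $S\cap B(x,2M+1)$.
2. Every edge of $\partial A_M(S)$ has its inner end in $S$ and its outer end outside $S$.
3. All components of $A_M(S)$ and of its complement have more than $M$ vertices.

Below, $S$ is the set of red vertices.

LEMMA 3.6. *Assume that $G$ has superlinear growth and that $\kappa e^{-\beta/2}\le1/4$. Then the $\mu$-probability that $o$ is an end of an edge of $\partial A_M(S)$ tends to $0$ as $M\to\infty$.*

PROOF. Take a Følner sequence. By filling holes we may assume that $\Lambda_n$ has none. Then $A=A_M(S\cap\Lambda_n)$ is contained in $\Lambda_n$, and $\mathcal E_A$ occurs by item 2.

For each component $K$ of $A$, take the droplet $\hat K$ and the holes of $K$. These droplets lie in $\Lambda_n$. Their boundaries partition $\partial A$, so they determine $A$. Each contains a component of $A$ or of $V\setminus A$, and thus has more than $M$ vertices.

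Put $z=e^{1-\beta/2}$ and
$$\delta_M=\sum_{L\ni o,\ |L|>M}z^{|\partial L|},$$
the sum being over droplets. Since $\kappa z\le e/4<1$, Theorem 2.1 gives $\delta_M\to0$. By Proposition 3.5(a),
$$\mu_{\Lambda_n}\big[e^{|\partial A|}\big]\le e^{o(|\Lambda_n|)}\prod_{L\subset\Lambda_n,\ |L|>M}\big(1+z^{|\partial L|}\big)\le\exp\big[|\Lambda_n|(\delta_M+o(1))\big].$$
Jensen's inequality gives $\mu_{\Lambda_n}[|\partial A|]\le|\Lambda_n|(\delta_M+o(1))$.

If $B(x,R)\subset\Lambda_n$, then $\mu_{\Lambda_n}$ lies stochastically between $\mu$ and $\mu_{B(x,R)}$. Hence the spins seen from a uniform vertex of $\Lambda_n$ converge in law to $\mu$. By item 1, the probability in the statement is at most $2\delta_M$. $\square$

PROOF OF THEOREM 3.2. Write $y=\kappa e^{-\beta/2}$.

(a) If $\beta<\beta_c$, then $C$ is finite $\phi^0$-almost surely. Proposition 3.5(c), Theorem 2.1 and Lemma 2.2 give
$$1=\sum_{L\ni o}\phi^0(|C|<\infty,\ \hat C=L)\le q\sum_{m\ge D}y^m.\tag{3.6}$$
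If $e^{\beta/2}>2\kappa q^{1/D}$, then the right side is at most $2qy^D<1$, which is impossible.

(b) Let $\beta>\beta_c$. Lemma 2.3(b) gives $y\le\kappa q^{-1/(2D)}\le1/4$. Under $\mu$, the vertex $o$ lies in an infinite red component with probability at least $\theta>0$. Such a component therefore exists almost surely, and it is contained in $A_M(S)$ for every $M$.

If $o\notin A_M(S)$, then either no infinite red component meets $B(o,n)$, or $\partial A_M(S)$ has an edge in $B(o,n)$. Letting $M\to\infty$ and then $n\to\infty$, we conclude from Lemma 3.6 that $\mu(o\notin A_M(S))\to0$.

Suppose that $o$ is white and belongs to $A_M(S)$. Then $o$ lies in a finite component $K$ of $V\setminus S'$. Every edge of $\partial K$ has a white inner end and a red outer end, and so the same is true of the droplet $\hat K$. By (3.3) and Proposition 3.5(b),
$$(1-1/q)(1-\theta)=\mu(s_o=0)\le\sum_{m\ge D}y^m\le\tfrac43\kappa^Dq^{-1/2}.$$
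Thus $\theta(\beta)\ge1-2\kappa^Dq^{-1/2}$ for all $\beta>\beta_c$. Right-continuity gives the same bound at $\beta_c$.

(c) Let $\beta\uparrow\beta_c$ in the equality in (3.6). Each term converges, by left-continuity. Since $y\le1/2$ near $\beta_c$, Proposition 3.5(c) provides a summable bound. The equality therefore holds at $\beta_c$. $\square$

3.3. *Correlation bounds at fixed $\beta$.* On a nonamenable graph, part (b) of Lemma 3.4 is not available. We use upper bounds on correlations in its place. Bounds of the first kind below are known for factors of independent processes and are used in [17]. The argument for Lemma 3.8(b) adapts one from [16].

LEMMA 3.7. *Let $G$ be unimodular, and let $(\xi_x)$ be a bounded invariant process with $\sum_y|\operatorname{Cov}(\xi_o,\xi_y)|<\infty$. Then $\operatorname{Var}(P\xi(o))\le\rho^2\operatorname{Var}(\xi_o)$.*

PROOF. By unimodularity, $\operatorname{Cov}(P^i\xi(o),P^j\xi(o))$ depends only on $i+j$. Call it $c_{i+j}$, and assume that $c_0,c_2>0$, the other case being trivial. The Cauchy–Schwarz inequality gives $c_{2n}^2\le c_{2n-2}c_{2n+2}$, and so $c_{2n}\ge c_0(c_2/c_0)^n$. On the other hand, $P^{2n}(o,y)\le\rho^{2n}$, and so $c_{2n}=O(\rho^{2n})$. Hence $c_2\le\rho^2c_0$. $\square$

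LEMMA 3.8. *Let $\beta>0$ and $q\ge2$.*

(a) *If $G$ is unimodular, then $\operatorname{Var}(Ph(o))\le\rho^2\theta(1-\theta)$.*

(b) *In general, some neighbor $y$ of $o$ satisfies $\mu(s_o=1,s_y=0)\ge\frac{\iota}{D+\iota}\,r(1-r)$.*

PROOF. We fix $\beta$ and vary the field $t$. The function $r(t)$ is nondecreasing, and so it is differentiable at almost every $t>0$. By right-continuity at $t=0$, it suffices to prove both statements at such $t$.

For finite $K$ and $\tau>0$, the FKG inequality in finite volume gives, in the limit,
$$\frac{\mu[s_o\exp(\tau\sum_{y\in K}s_y)]}{\mu[\exp(\tau\sum_{y\in K}s_y)]}\le r(t+\tau).$$
Differentiating at $\tau=0$ and letting $K\uparrow V$, we find
$$\sum_y\operatorname{Cov}(s_o,s_y)\le r'(t)<\infty.\tag{3.7}$$

(a) Conditioning on the edges in finite volume shows that $\operatorname{Cov}(s_o,s_y)\ge(1-1/q)^2\operatorname{Cov}(h_o,h_y)\ge0$. Hence Lemma 3.7 applies to $h$.

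(b) Let $c(x,y)$ be the correlation coefficient of $s_x$ and $s_y$. The spins remain positively associated after conditioning on $s_y$. Because $s_y$ takes only two values, the law of total covariance gives $c(x,z)\ge c(x,y)c(y,z)$.

Let $c_*$ be the minimum of $c(o,y)$ over the neighbors of $o$. Since $|B(o,n)|\ge(1+\iota/D)^n$, we have $\sum_yc(o,y)\ge c_*^n(1+\iota/D)^n$ for all $n$. Now (3.7) forces $c_*\le D/(D+\iota)$. Finally, $\mu(s_o=1,s_y=0)=(1-c(o,y))\,r(1-r)$. $\square$

3.4. *Nonamenable graphs.* Define
$$a=\frac{\log q}{\beta},\qquad a_*=\frac{D+\iota}{2}=\inf_B\frac{\bar e(B)}{|B|},\qquad b=\sum_{y\sim o}\mathbf P(h_o=1,h_y=0).$$
The next lemma holds on every transitive graph. It bounds the boundary density $b$ of the infinite clusters by a multiple of $\theta$, however small $\theta$ may be.

LEMMA 3.9. *Let $\eta>0$. For all sufficiently large $q$ and all $\beta$ with $\theta(\beta)>0$,*
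$$a+\frac{b}{2\theta}\le a_*+\eta.$$

PROOF. Fix a finite set $B$ with $\bar e(B)\le(a_*+\eta/2)|B|$, and let $\Lambda$ contain $B$ and its neighbors. Under $\phi^1_\Lambda$, let $Y$ be the number of vertices of $B$ in the boundary cluster. Let $X$ be the number of open edges of that cluster that touch $B$, and put $U=Y\log q-\beta X$.

Condition on the edges not touching $B$. If they join no outer end of $\partial B$ to the boundary, then $U=0$. In any case, closing the $X$ edges isolates the $Y$ vertices and leaves the other clusters intact. This multiplies the weight by at least $e^U$. Each of the $2^{\bar e(B)}$ configurations therefore has conditional probability at most $e^{-U}$. Since $Ue^{-U}\le1$,
$$\limsup_{\Lambda\uparrow V}\phi^1_\Lambda[U]\le2^{\bar e(B)}|\partial B|\,\theta.$$

The mean of $Y$ tends to $\theta|B|$. The quantity $\mathbf P(h_x=1,h_y=0)$ is symmetric in $x$ and $y$, so
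$$\limsup_{\Lambda\uparrow V}\phi^1_\Lambda[X]\le\sum_{xy\text{ touching }B}\mathbf P(h_x=h_y=1)\le\theta\,\bar e(B)-\tfrac12b|B|.$$
Combining these bounds and dividing by $\beta\theta|B|$ gives
$$a+\frac b{2\theta}\le\frac{\bar e(B)}{|B|}+\frac{D\,2^{\bar e(B)}}{\beta}.$$
By Lemma 2.3(b), the last term is at most $\eta/2$ for large $q$. $\square$

The complementary estimate is a Peierls bound of the type used in [14, 18].

LEMMA 3.10. *Let $G$ be nonamenable and $0<\eta\le\iota/2$. Then $\theta(\beta)\to1$ as $q\to\infty$, uniformly over all $\beta$ for which $a\le a_*-\eta$.*

PROOF. The weight $u$ factors over components. Hence the $\mu_\Lambda$-probability that a given connected set $K$ is a white component is at most $u(K)=e^{-\beta\bar e(K)}Z_{q-1}(K)$.

Let $\omega$ be a configuration on $K$ with clusters $K_1,\dots,K_k$. By Lemma 2.2,
$$\bar e(K)-|\omega|\ge\tfrac12\Big(\sum_j|\partial K_j|+|\partial K|\Big)\ge\tfrac12(Dk+\iota|K|).$$
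Thus $\omega$ contributes at most $\exp\{-\beta[(D/2-a)k+\iota|K|/2]\}$ to $u(K)$. The bracket is affine in $k$, and it is at least $\eta|K|$ both at $k=0$ and at $k=|K|$. Therefore $u(K)\le(2^{D/2}e^{-\beta\eta})^{|K|}$.

At most $(eD)^n$ connected sets of size $n$ contain $o$, so
$$1-r\le\sum_{n\ge1}\big(eD\,2^{D/2}e^{-\beta\eta}\big)^n.$$
This tends to 0 because $\beta\ge(\log q)/a_*$. $\square$

PROOF OF THEOREM 3.3. Choose $\eta\in(0,\iota/2]$ small, and then $q$ large. Suppose that $0<\theta<1-\varepsilon$. Lemma 3.10 gives $a>a_*-\eta$, and Lemma 3.9 then gives $b\le4\eta\theta$.

For every neighbor $y$ of $o$, we have $\mu(s_o=1,s_y=0)\le b+1/q$. Also $r(1-r)\ge\theta(1-\theta)/2$. Lemma 3.8(b) therefore gives
$$\theta(1-\theta)\le\frac{2(D+\iota)}{\iota}\Big(4\eta+\frac1q\Big).$$
For small $\eta$ and large $q$ the right side is less than $\varepsilon^2$, which forces $\theta<\varepsilon$.

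If $G$ is unimodular, then Lemma 3.8(a) and the Cauchy–Schwarz inequality give
$$\theta-b/D=\mathbf E[h_o\,Ph(o)]\le\theta^2+\rho\,\theta(1-\theta).$$
Hence $b\ge D(1-\rho)\theta(1-\theta)>D(1-\rho)\varepsilon\theta$. This contradicts $b\le4\eta\theta$ when $\eta$ is small. $\square$

3.5. *Proof of Theorem 3.1.* Define $\beta_*=\inf\{\beta:\theta(\beta)\ge1-\varepsilon\}$. By Theorem 3.2 in the amenable case, and by Lemma 3.10 in the nonamenable case, $\beta_*$ is finite for large $q$ and $\limsup\beta_*/\log q\le1/a_*$. Lemma 3.9 gives $\liminf\beta_c/\log q\ge1/a_*$. Since $\beta_c\le\beta_*$, part (c) follows.

Right-continuity gives $\theta(\beta_*)\ge1-\varepsilon$. For $\beta<\beta_*$ we have $\theta(\beta)<1-\varepsilon$. Theorems 3.2 and 3.3 then give $\theta(\beta)\le\varepsilon$ in general and $\theta(\beta)=0$ in the unimodular case. This proves (a) and (b). $\square$

**4. Structure of the phase transition for small spectral radius.** In Theorem 3.1, how large $q$ must be depends on the graph. We now show that any $q>2$ suffices when $\rho$ is small enough. Let $w_1>0$ be the point at which a line through the origin is tangent to $\gamma$; its existence and uniqueness are shown in Lemma 4.3. Define
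$$\theta_1(q)=\gamma(w_1),\qquad\lambda_1(q)=w_1/\gamma(w_1).$$

THEOREM 4.1. *Consider unimodular transitive graphs.*

(a) *For every $q_0>2$ there exists $\rho_0>0$ such that $\theta(\beta_c)>0$ whenever $\rho\le\rho_0$ and $q\ge q_0$.*

(b) *As $\rho\to0$, we have $D\beta_c\to\lambda_1(q)$ and $\theta(\beta_c)\to\theta_1(q)$, uniformly for $q$ in compact subsets of $(2,\infty)$.*

Thom [24] proved that every finitely generated nonamenable group has Cayley graphs of arbitrarily small spectral radius. Hutchcroft [17] proved that $\theta(\beta_c)=0$ for $q=2$ on every nonamenable Cayley graph. With part (a), these results give the following.

COROLLARY 4.2. *Every finitely generated nonamenable group has a Cayley graph on which the Potts transition is continuous for $q=2$ and discontinuous for every $q\ge3$.*

The proof of the theorem uses two lemmas. The first follows the argument of Lemma 3.9 in [9].

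LEMMA 4.3. *Let $q>2$. Define $\psi(w)=\gamma(w)/w$ for $w>0$, and $\psi(0)=1/q$. There exists $w_1>\log(q-1)$ such that $\psi$ is strictly increasing on $[0,w_1]$ and strictly decreasing on $[w_1,\infty)$.*

PROOF. We have
$$\gamma''(w)=\frac{qe^w(q-1-e^w)}{(e^w+q-1)^3},\qquad|\gamma''|\le\gamma'\le\tfrac12.\tag{4.1}$$
Thus $\gamma$ is strictly convex up to $\log(q-1)>0$ and strictly concave afterward. The function $w^2\psi'(w)=w\gamma'(w)-\gamma(w)$ vanishes at 0, has derivative $w\gamma''(w)$, and tends to $-1$. On $(0,\infty)$ it therefore has exactly one zero. This zero exceeds $\log(q-1)$, and the sign changes there from positive to negative. $\square$

The second lemma shows that wired boundary conditions sustain any density at which the spins tend to turn red.

LEMMA 4.4. *Let $G$ be unimodular, and let $g:[0,1]\to[0,1]$ be nondecreasing and $\ell$-Lipschitz. Assume that under every $\mu_\Lambda$, each $x\in\Lambda$ is red with probability at least $g(Ps(x))$, given the other spins. If $g(r_0)\ge r_0+\ell\rho$, then $r\ge r_0$.*

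PROOF. Define configurations $\xi^n\in\{0,1\}^V$, starting from $\xi^0\equiv1$. At each step assign fresh independent uniform labels, and select the vertices whose labels are smaller than those of all their neighbors. Each selected $x$ independently receives the value 1 with probability $g(P\xi^n(x))$, and 0 otherwise.

Each $\xi^n$ is invariant and has finite range of dependence. Put $r_n=E\xi^n_o$. If $r_n\ge r_0$, then Lemma 3.7 gives $Eg(P\xi^n(o))\ge g(r_n)-\ell\rho\ge r_0$. Since $r_{n+1}$ is a convex combination of this expectation and $r_n$, induction shows that $r_n\ge r_0$ for all $n$.

Now fix $\Lambda$ and run a second chain from the all-red state. It updates the selected vertices of $\Lambda$ one at a time, using the conditional probabilities of $\mu_\Lambda$. Selected vertices are never adjacent, so the hypothesis allows a coupling in which the second chain dominates $\xi^n$ at all times. Its law converges to $\mu_\Lambda$. Hence $\mu_\Lambda(s_o=1)\ge r_0$, and we let $\Lambda\uparrow V$. $\square$

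PROOF OF THEOREM 4.1. (b) It suffices to consider a sequence of graphs and parameters along which $\rho\to0$ and $q$ converges to a limit in $(2,\infty)$. We write $w_1,\theta_1,\lambda_1$ for the values at the limit.

We first bound $\beta_c$ from above. Fix $\lambda>\lambda_1$, and estimate the odds in (3.4) by using (2.2) with $q-1$ in place of $q$. Hoeffding's lemma gives
$$\log\Big(1+\frac{e^w-1}{q-1}\Big)\le\frac{w}{q-1}+\frac{w^2}{8}.$$
Put $Q=D^{-2}\sum_Kn_K^2\in[0,1]$. The product in (2.2) is then at most $e^{\lambda(1-m)/(q-1)}(1+Qe^{\lambda^2/8})$.

By comparison with Bernoulli percolation, two vertices $y,z$ are connected under a free measure with probability at most $\sum_{n\ge0}\lambda^nP^n(y,z)$. Averaging over the neighbors $y,z$ of $x$, we see that for $\lambda\rho\le1/2$ the mean of $Q$ is at most
$$\sum_{n\ge0}\lambda^nP^{n+2}(x,x)\le2\rho^2.$$
It follows that the hypothesis of Lemma 4.4 holds with $\ell=\lambda$ and
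$$g(m)=\frac1q+\frac{q-1}{q}\,\gamma\Big(\lambda\frac{qm-1}{q-1}-2\rho^2e^{\lambda^2/8}\Big).$$
Take $r_0=[1+(q-1)\theta_1]/q$. In the limit, $\gamma(\lambda\theta_1)>\gamma(w_1)=\theta_1$, so eventually $g(r_0)\ge r_0+\lambda\rho$. By Lemma 4.4 and (3.3), $\theta\ge\theta_1>0$. We conclude that $\limsup D\beta_c\le\lambda_1$.

Next, Lemma 2.3(b), Taylor's formula with (4.1), and Lemma 3.8(a) give $\theta\le\gamma(\lambda\theta)+\lambda^2\rho^2\theta$ for every $\beta$. For $\beta>\beta_c$ we divide by $\theta$ and obtain
$$\lambda\,\psi(\lambda\theta)\ge1-\lambda^2\rho^2.\tag{4.2}$$
By right-continuity, (4.2) also holds at $\beta_c$. Every limit point $(\bar\lambda,\bar\theta)$ of $(D\beta_c,\theta(\beta_c))$ therefore satisfies $\bar\lambda\le\lambda_1$ and $\bar\lambda\psi(\bar\lambda\bar\theta)\ge1$. By Lemma 4.3, the maximum of $\psi$ is $1/\lambda_1$ and is attained only at $w_1$. Hence $(\bar\lambda,\bar\theta)=(\lambda_1,\theta_1)$.

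(a) In view of (b), it suffices to treat $q\ge10^4$ and $\rho\le1/250$. At $\lambda=4\log q$, the odds in (3.4) are at least $q$ whenever $m\ge3/4$. Apply Lemma 4.4 with $r_0=0.9$ and $\ell=20$, taking $g$ equal to 0 on $[0,0.75]$, equal to $0.99$ on $[0.8,1]$, and linear in between. We obtain $r\ge0.9$, and hence $D\beta_c\le4\log q$.

Let $\lambda\le5\log q$. For $0\le c\le1/10$,
$$\gamma(\lambda c)\le\lambda c\,e^{\lambda c}/q\le5c\,q^{-1/2}\log q\le c/2.$$
Consequently $\gamma(\lambda c)\le c/2+100c^2$ on $[0,1]$. Lemmas 2.3(b) and 3.8(a) give
$$\theta\le\theta/2+100(\theta^2+\rho^2\theta).$$
Thus either $\theta=0$ or $\theta\ge1/200-\rho^2\ge1/250$. Right-continuity yields $\theta(\beta_c)\ge1/250$. $\square$

**5. Comparison of the amenable and nonamenable cases.** The analysis in [9] distinguishes two values of the coupling. At the first, a line through the origin becomes tangent to a convex–concave curve and an ordered solution appears. At the second, that solution has the same free energy as the disordered one.

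Both values have counterparts here. On an amenable graph the free and wired measures have the same free energy, and the transition occurs where the weight $e^{\beta D/2}$ of an ordered vertex matches, to leading order, the weight $q$ of a disordered one. On a nonamenable graph the boundary sustains order sooner, and $D$ is replaced by $D+\iota$. In the limit $\rho\to0$, Theorem 4.1 shows that the transition occurs exactly at the tangent value.

Two questions are not settled by these arguments. On nonunimodular graphs we have proved a jump from at most $\varepsilon$ to at least $1-\varepsilon$, but not that it starts from 0. Also, we expect the transition on every nonamenable transitive graph to be discontinuous for all $q>2$. We have proved discontinuity only when $q$ is large in terms of the graph, or when the graph is unimodular and $\rho$ is small in terms of $q-2$.
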